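\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hypertexnames=false]{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\H}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
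\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\title{Bottlenecks, monopoles, and the density of small Hodge Laplacian eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed hyperbolic 3-manifold of large volume, the number of eigenvalues below $2$ of the Hodge Laplacian on coclosed 1-forms is at least a universal constant times the volume. We deduce this from a universal bound, strictly less than $2$, for the bottom of the coclosed $L^2$ spectrum of an arbitrary noncompact hyperbolic 3-manifold. For expanding families the threshold $2$ can be replaced by any number larger than $1$. The proof shows that a spectral gap larger than $1$ forces long necks, and then uses the Seiberg--Witten equations to drive a current through such a neck.
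\end{abstract}

The Alon--Boppana principle says that a large hyperbolic manifold cannot have a spectral gap for functions much larger than that of hyperbolic space. For 1-forms this principle fails. The coexact spectrum of $\H^3$ reaches zero, yet Abdurrahman--Adve--Giri--Lowe--Zung \cite{AAGLZ} constructed hyperbolic homology spheres of unbounded volume whose first coexact eigenvalue $\lambda_1^*$ stays away from zero. Lower bounds for $\lambda_1^*$ are available in terms of stable isoperimetric constants \cite{LS,Rudd}. Here we ask how much low spectrum a large hyperbolic 3-manifold is forced to have.

The number $2$ has a special role in this question. Lin and Lipnowski \cite{LL1}, refining \cite{Lin}, proved that a hyperbolic rational homology sphere with $\lambda_1^*>2$ has no irreducible solutions to the Seiberg--Witten equations, and found 23 such manifolds of small volume. More recently they found an infinite family with $\lambda_1^*\geq 0.8196$, and conjectured that there is an infinite family with $\lambda_1^*>2$ \cite{LL2}.

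All hyperbolic manifolds in this paper are complete, connected and oriented. For a closed one $M$, with coexact 1-form eigenvalues $\lambda_1^*\le\lambda_2^*\le\cdots$, let
$$N(M,\lambda)=b_1(M)+\#\{j:\lambda_j^*<\lambda\}$$
be the number of eigenvalues below $\lambda$ on coclosed 1-forms. Our main result is a lower bound of Weyl type that holds already below $2$.

\begin{thm}[cf. Theorem \ref{thm:count}]\label{intro:count}
There are constants $\delta,c,V_0>0$ such that every closed hyperbolic 3-manifold with $\vol(M)\geq V_0$ satisfies
$$N(M,2-\delta)\geq c\vol(M).$$
\end{thm}

Nothing is assumed about the injectivity radius, the homology or the local geometry of $M$. The linear rate is optimal, since $N(M,2)\leq C_r\vol(M)$ when $\inj(M)\geq r$. By the examples of \cite{LL2}, the theorem is false with $0.8196$ in place of $2-\delta$.

\begin{cor}[cf. Corollary \ref{cor:finite}]
For every $k$, only finitely many closed hyperbolic 3-manifolds satisfy $N(M,2-\delta)\leq k$.
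\end{cor}

The case $k=0$ already shows that the conjecture of \cite{LL2} is false.

Theorem \ref{intro:count} comes from a statement about open manifolds, in which the fundamental group need not be finitely generated. See Lott \cite{Lott} for earlier work on the 1-form spectrum of geometrically infinite manifolds.

\begin{thm}[cf. Theorem \ref{thm:open}]\label{intro:open}
Every noncompact hyperbolic 3-manifold carries a coclosed $L^2$ 1-form $\omega$ with
$$\norm{d\omega}_2^2<(2-\delta)\norm{\omega}_2^2 .$$
\end{thm}

There is a second threshold at $1$, which comes from the volume growth of $\H^3$. For instance, a hyperbolic rational homology sphere with $\lambda_1^*\geq1+\e$ is quasi-isometric to a tree, with constants depending only on $\e$ (Proposition \ref{prop:bottleneck}). This leads to a substitute for the Alon--Boppana bound for expanders.

\begin{thm}[cf. Theorem \ref{thm:count}]\label{intro:expander}
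For all $h,\e>0$ there are $c,V_0>0$ with the following property. If $M$ is a closed hyperbolic 3-manifold with $\vol(M)\geq V_0$ whose first positive eigenvalue on functions is at least $h$, then
$$N(M,1+\e)\geq c\vol(M).$$
\end{thm}

We outline the proof of Theorem \ref{intro:open}. If the coclosed spectral gap exceeds $1$, the projection onto exact forms decays faster than the volume grows. This forces every geodesic to pass through bottlenecks, and the absence of $L^2$ harmonic forms then produces arbitrarily long necks of bounded width. We cut out such a neck and embed it in a closed manifold with a taut foliation, in such a way that its cross section is homologous to a union of tori. Theorems of Gabai, Kronheimer--Mrowka and Taubes then give solutions of the perturbed Seiberg--Witten equations whose spinor carries any prescribed current through the neck. On the other hand, we show that when the gap is at least $2-\delta$, a long neck transmits very little current.

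The estimates for spinors start from the pointwise identity of Lin--Lipnowski \cite{LL1}. The passage from taut foliations to monopoles follows Kronheimer--Mrowka \cite{KM97,KM04}. The overall strategy is modelled on the width estimates for positive scalar curvature of Gromov--Lawson \cite{GL}.

\begin{remark}
The constant $\delta$ comes from a compactness argument and is not explicit. We do not determine the optimal threshold, and we do not know whether the term $b_1(M)$ can be dropped from Theorem \ref{intro:count}.
\end{remark}

\section{Coclosed forms and necks}\label{sec:necks}

\subsection{The curl operator}
Let $X$ be a hyperbolic 3-manifold. We identify 1-forms with vector fields and write $\curl=\star d$ and $\dv=-d^*$. The space of $L^2$ 1-forms is the orthogonal sum $\cE\oplus\cK$, where $\cE$ is the closure of $dC_c^\infty(X)$ and $\cK$ consists of the coclosed forms. Let $P$ be the orthogonal projection onto $\cE$.

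By Chernoff \cite{Chernoff}, $\curl$ is essentially self-adjoint on compactly supported smooth forms, and $e^{it\curl}$ propagates with at most unit speed. It vanishes on $\cE$ and preserves $\cK$. Set
$$\lambda^*(X)=\inf\operatorname{spec}(\curl^2|_{\cK})=\inf\left\{\frac{\norm{d\omega}_2^2}{\norm{\omega}_2^2}:0\neq\omega\in\cK,\ d\omega\in L^2\right\}.$$
For a rational homology sphere this is $\lambda_1^*$. If $\lambda^*(X)>0$, then every closed $L^2$ form lies in $\cE$.

The first lemma is an instance of the finite propagation method of \cite{CGT}.

\begin{lem}\label{lem:prop}
Suppose $\lambda^*(X)\geq T^2$ with $T>0$. For each $R>0$ there is an operator $F_R$ on $L^2$ 1-forms with $\norm{F_R-P}\leq2e^{-TR}$ such that $F_R\eta$ is supported within distance $R$ of $\supp\eta$. If $d\eta\in L^2$, then $F_R\eta-\eta$ is supported within distance $R$ of $\supp d\eta$.
\end{lem}
\begin{proof}
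Take $F_R=f(\curl)$, where
$$f(t)=\frac{\cos\big(R\sqrt{t^2-T^2}\big)}{\cosh (RT)}.$$
Then $f(0)=1$ and $|f(t)|\leq2e^{-TR}$ for $|t|\geq T$, which gives the norm bound. The functions $f(t)$ and $(f(t)-1)/t$ are bounded on $\R$ and entire of exponential type $R$, so their Fourier transforms are supported in $[-R,R]$. The support statements follow from unit propagation speed.
\end{proof}

Thin parts produce small eigenvalues. This is well known; compare \cite{DM,LL1}.

\begin{lem}\label{lem:thin}
For every $k$ there is $r\in(0,1)$ such that if $\inj(X)<r$, then $X$ carries $k$ coclosed forms with disjoint compact supports, each satisfying $\norm{d\omega}_2<\norm\omega_2$.
\end{lem}
\begin{proof}
For small $r$, the manifold contains either a cusp or a Margulis tube of very large radius. In a tube with metric $ds^2+\cosh^2\!s\,dt^2+\sinh^2\!s\,d\phi^2$, the form $f(s)\,dt$ is coclosed and has Rayleigh quotient $\int f'^2\tanh s/\int f^2\tanh s$. We take $f$ to be one of $k$ disjoint wide bump functions.

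A cusp is the quotient of a horoball $\{z>1\}$ by a group of translations, which we may assume contains a translation in the $x$ direction. The form $f(z)g(y)\,dx$ is coclosed, with Rayleigh quotient
$$\frac{\int z^2(f'^2g^2+f^2g'^2)\,z^{-1}\,dx\,dy\,dz}{\int f^2g^2\,z^{-1}\,dx\,dy\,dz}.$$
We take $f$ to be a wide bump function of $\log z$. We take $g=1$ in rank two, and $g$ a much wider bump function in rank one.
\end{proof}

In particular there is a universal $r_0\in(0,1)$ such that $\lambda^*(X)\geq1$ implies $\inj(X)\geq r_0$. For such $X$, let $m_x$ be a fixed radial bump function of integral one supported in $B(x,r_0/4)$.

\begin{lem}\label{lem:path}
Suppose $\inj(X)\geq r_0$. For every path $\alpha$ from $x$ to $y$ there is a smooth 1-form $\theta_\alpha$, supported within distance $1$ of $\alpha$, with $\dv\theta_\alpha=m_x-m_y$ and $\norm{\theta_\alpha}_\infty\leq C$. The constant $C$ is universal.
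\end{lem}
\begin{proof}
First suppose $d(x,y)\leq r_0/4$. Let $x_s$ be the unit speed geodesic from $x$ to $y$, and let $V$ be the local Killing field translating along it. Then $(\int m_{x_s}ds)V$ has divergence $m_x-m_y$.

In general, choose a chain of points of $\alpha$ from $x$ to $y$ with steps at most $r_0/4$, using as few points as possible, and add the forms for consecutive pairs. Nonconsecutive points of the chain are more than $r_0/4$ apart, so the supports have bounded overlap.
\end{proof}

\begin{lem}\label{lem:div}
Let $v$ be an $L^2$ 1-form whose divergence is supported in two disjoint balls of radius $R$ and has integral zero on each. Then $\norm{Pv}_2\leq C_R\norm{\dv v}_2$.
\end{lem}
\begin{proof}
For $\varphi\in C_c^\infty(X)$ we have $\ip{v,d\varphi}=-\int\varphi\dv v$. On each ball we may subtract from $\varphi$ its mean and apply the Poincar\'e inequality \cite{Buser}.
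\end{proof}

\subsection{Bottlenecks}
The conclusion of the next proposition is Manning's bottleneck property, which characterizes the geodesic spaces that are quasi-isometric to trees \cite{Manning}.

\begin{prop}\label{prop:bottleneck}
For every $T>1$ there is $\rho>0$ with the following property. Let $\lambda^*(X)\geq T^2$, let $\g$ be a minimizing geodesic segment in $X$, and let $o$ be a point of $\g$ at distance more than $\rho$ from its endpoints. Then every path joining the endpoints of $\g$ meets $B(o,\rho)$.
\end{prop}
\begin{proof}
Constants in this proof depend only on $T$. Let $K=4/(T-1)$, let $R$ be large, and set $\rho=(K+3)R+9$ and $B=B(o,\rho-2)$. Suppose a path $\alpha$ with the same endpoints avoids $B(o,\rho)$. Then $z=\theta_\g-\theta_\alpha$ is bounded, compactly supported and coclosed, and $z=\theta_\g$ on $B$.

Write $o=\g(s_0)$. Let $h$ be the function $d(\g(0),\cdot)-s_0$, truncated to take values in $[0,1]$, so that $\ip{\theta_\g,dh}=1$. Let $\zeta$ be a Lipschitz cutoff that is $1$ within distance $R+2$ of $\g$ and $0$ beyond distance $R+3$. Put $\eta=\zeta\,dh$.

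Each point of $\supp\eta$ is within $R+3$ of a point $\g(s)$ with $|s-s_0|\leq R+4$. Thus $\supp\eta$ lies within $2R+7$ of $o$ and is covered by $O(R)$ balls of radius $R+4$. Hence
$$\norm\eta_2\leq C\sqrt R\,e^{R}.$$
The form $d\eta=d\zeta\wedge dh$ vanishes within $R+2$ of $\g$. By Lemma \ref{lem:prop}, $F_R\eta=dh$ on $\supp\theta_\g$, and $F_R\eta$ is supported in $B$. Since $\ip{z,P\eta}=0$, we obtain
$$1=\int_B\ip{z,F_R\eta}=\int_B\ip{\theta_\g,(F_R-P)\eta}-\int_{X\setminus B}\ip{z,P\eta}.$$

As $\g$ is minimizing, $\norm{\theta_\g}_{L^2(B)}\leq C\sqrt R$. So the first term is at most $CRe^{-(T-1)R}$ in absolute value.

For the second term, cut $X\setminus B$ into unit shells at distance $j$ to $j+1$ from $B(o,2R+7)$, where $j\geq(K+1)R$. Such a shell has volume at most $Ce^{2(2R+j)}$, and on it $P\eta=(P-F_j)\eta$. By Cauchy--Schwarz, the second term is bounded by
$$C\sum_j e^{2R+j}e^{-Tj}\sqrt R\,e^R\leq C\sqrt R\,e^{-R}.$$
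Both bounds tend to zero as $R\to\infty$, which is a contradiction.
\end{proof}

\subsection{Necks}
A \emph{neck} of length $L$ and width $\Lambda$ in $X$ consists of a unit speed geodesic $\g:[0,L]\to X$ and a 1-Lipschitz function $\tau:X\to[0,L]$ with $\tau(\g(t))=t$, such that:
\begin{enumerate}[label=(\alph*)]
\item the set $\{0<\tau<L\}$ is bounded;
\item $\tau$ is constant near every point $x\notin B(\g(\tau(x)),\Lambda)$;
\item every ball $B(\g(t),\Lambda)$ contains a loop that is not contractible in $X$.
\end{enumerate}
A neck may have bounded side pockets of arbitrarily large volume, on which $\tau$ is constant.

\begin{prop}\label{prop:neck}
For every $T>1$ there is $\Lambda\geq1$ such that every noncompact $X$ with $\lambda^*(X)\geq T^2$ contains necks of width $\Lambda$ and of every length $L\geq\Lambda+2$.
\end{prop}
\begin{proof}
Let $\Lambda=4\rho+3$ and fix $p\in X$. A \emph{branch at level} $a>2\rho+2$ is an unbounded component of $X\setminus\overline B(p,a)$. Only finitely many components of this open set meet the sphere of radius $a+1$. So the branches at a given level cover all of $X$ except a bounded set, and each branch contains a branch at every higher level.

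We first show that the frontier of a branch has diameter at most $4\rho+2$. Let $y,y'$ be frontier points, and let $o$ be the point at distance $\rho+1$ from $y'$ on a minimizing geodesic from $p$ to $y'$. Follow a minimizing geodesic from $p$ to $y$, and then a path from $y$ to $y'$ outside $B(p,a-\frac12)$. By Proposition \ref{prop:bottleneck} this route meets $B(o,\rho)$, necessarily in its first part. The meeting point is within $2\rho+1$ of both $y$ and $y'$.

Next we show that some branch contains only one branch at the level $L$ higher. Suppose not. Take distinct branches $W,W'$ at a level $a$, and let $h=\min\{1,\dist(\cdot,X\setminus W)\}$. The form $dh$ is closed and compactly supported, so it lies in $\cE$. Thus there are functions $\psi=h-\varphi$, with $\varphi\in C_c^\infty(X)$, for which $\norm{d\psi}_2$ is arbitrarily small.

Given $\psi$, choose branches $W=W^0\supset W^1\supset\cdots$ at levels $a+kL$, each carrying at most half of the energy $\int|d\psi|^2$ of the previous one. Pick a frontier point $y_k$ of $W^k$. For $k\geq1$, the diameter bound gives a path from $y_k$ to $y_{k+1}$ of length at most $L+\Lambda$ whose 1-neighborhood lies in $W^{k-1}$. By Lemma \ref{lem:path},
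$$\Big|\int\psi\,(m_{y_k}-m_{y_{k+1}})\Big|\leq C_L2^{-k/2}\norm{d\psi}_2 .$$
For large $k$ we have $\int\psi\,m_{y_k}=1$. Summing, and joining $y_1$ to $p$, gives
$$\Big|1-\int\psi\,m_p\Big|\leq C_{a,L}\norm{d\psi}_2.$$
The same argument in $W'$ gives $|\int\psi\,m_p|\leq C_{a,L}\norm{d\psi}_2$. This is a contradiction.

So there is a branch $W_0$ at a level $a$ that contains a unique branch $W_t$ at level $a+t$, for each $t\in[0,L]$. Take a minimizing geodesic from $p$ to a distant point of $W_L$, and let $\g(t)$ be its point at distance $a+t$ from $p$. Then $\g(t)$ is a frontier point of $W_t$. Put
$$\tau(x)=\sup\{t\in[0,L]:x\in W_t\},\qquad \sup\emptyset=0.$$
We have $\tau(\g(t))=t$. If $x\in W_t$ and $d(x,x')=s\le t$, then $x'\in W_{t-s}$, so $\tau$ is 1-Lipschitz. Property (a) holds because $W_0\setminus W_L$ is bounded.

For (b), let $t=\tau(x)$. If $d(p,x)>a+t$, then for all $s\le L$ up to some $t'>t$ a fixed small ball about $x$ is either contained in $W_s$ or disjoint from it. So $\tau=t$ on this ball. If $x\notin\overline{W_0}$, then $\tau=0$ near $x$. In the remaining cases, either $x$ is a frontier point of $W_0$, or $t>0$ and a minimizing geodesic from $p$ to $x$ crosses the frontier of each $W_s$, $s<t$, at distance $t-s$ from $x$. Either way $d(x,\g(t))\leq4\rho+2$.

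Finally, if $B(\g(t),\rho+2)$ were isometric to a ball in $\H^3$, we could go around $B(\g(t),\rho)$ inside it, contrary to Proposition \ref{prop:bottleneck}. This gives (c).
\end{proof}

Given a neck, write $X[s,t]=\{s\leq\tau\leq t\}$ and $B_s=B(\g(s),\Lambda+2)$. From now on our necks have $L\geq100\Lambda$.

\begin{lem}\label{lem:domain}
There is a compact connected irreducible smooth domain $\Omega\subset X$ with
$$X[2\Lambda+5,L-2\Lambda-5]\subset\Omega\subset\{1<\tau<L-1\}.$$
Its boundary contains no sphere, and it is the union of nonempty closed surfaces $\partial_1\Omega\subset\{\tau\leq\Lambda+4\}$ and $\partial_2\Omega\subset\{\tau\geq L-\Lambda-4\}$.
\end{lem}
\begin{proof}
Choose a compact connected smooth domain $U_1$ with $B_1\subset U_1\subset B(\g(1),\Lambda+3)$, and similarly $U_2$ about $\g(L-1)$. Let $\Omega$ be the closure of the component of $X\setminus(U_1\cup U_2)$ containing $\g(L/2)$.

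By (b), a path from $\g(L/2)$ must enter the interior of $U_1\cup U_2$ before $\tau$ reaches $1$ or $L-1$. This gives the second inclusion, and compactness follows from (a). Also by (b), a point with $\tau=t$ can be joined inside $\{\tau=t\}$ to $B(\g(t),\Lambda)$, and from there to $\g(t)$. This gives the first inclusion.

A sphere in the interior of $\Omega$ bounds a ball in $X$. By (c) this ball contains neither $U_1$ nor $U_2$, so it lies in $\Omega$. Thus $\Omega$ is irreducible. Its boundary meets both $U_1$ and $U_2$, so $\Omega$ is not a ball, and therefore no boundary component is a sphere.
\end{proof}

For a coclosed form $v$ on $\Omega$, let $\flux(v)$ be its outward flux through $\partial_2\Omega$. It equals $\int_\Omega\ip{v,dh}$ for any Lipschitz function $h$ that is $0$ on $\partial_1\Omega$ and $1$ on $\partial_2\Omega$.

We will use two kinds of cutoff. Let $0<s<t<L$ with $t-s\geq1$. First, let $h_{s,t}$ be $(\tau-s)/(t-s)$, truncated to take values in $[0,1]$. By (b) its differential is supported within distance $\Lambda$ of $\g([s,t])$, so
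\begin{equation}\label{eq:capacity}
\norm{dh_{s,t}}_2^2\leq C_\Lambda/(t-s).
\end{equation}
Second, let
$$\chi_{s,t}=\min\{1,\dist(\cdot,\{\tau\leq s\}\cup\{\tau\geq t\})\}.$$
The frontier of $\{s<\tau<t\}$ lies within $\Lambda$ of $\{\g(s),\g(t)\}$. So $d\chi_{s,t}$ is supported within $\Lambda+1$ of these two points, however large the side pockets are.

\section{Spinors and their currents}\label{sec:spinors}

Let $S$ be the spinor bundle of a spin$^c$ structure on an oriented Riemannian 3-manifold. We write Clifford multiplication as $i\sigma$, where $\sigma(v)$ is Hermitian and
$$\sigma(v)\sigma(w)=\ip{v,w}+i\sigma(v\times w).$$
Hermitian products are linear in the first variable. A spin$^c$ connection $A$ has Dirac operator $D=D_A=i\sum_j\sigma(e_j)\nabla_j$. Write the curvature of its determinant connection as $2i\star b$, so that $b=b_A$ is a real coclosed 1-form. On a hyperbolic manifold the Lichnerowicz formula is
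\begin{equation}\label{eq:lich}
D^2=\nabla^*\nabla+\sigma(b)-\tfrac32 .
\end{equation}
The \emph{current} of a spinor $\Phi$ is the real 1-form $\xi=\xi(\Phi)$ given by $\xi(v)=\ip{\sigma(v)\Phi,\Phi}$. We write $u=|\Phi|^2$. Then
\begin{equation}\label{eq:div}
|\xi|=u,\qquad\dv\xi=2\operatorname{Im}\ip{D\Phi,\Phi}.
\end{equation}

\subsection{The Lin--Lipnowski identity and its equality case}
The next lemma is the computation of \cite{LL1}, with the error terms for $D\Phi\neq0$ retained.

\begin{lem}\label{lem:identity}
Let $\Phi$ be a compactly supported $W^{1,4}$ spinor on an open subset of a hyperbolic 3-manifold, and let $E=\int u\,|D\Phi||\nabla\Phi|$. Then, with absolute implied constants,
\begin{align}
\int u|\nabla\Phi|^2+\tfrac12\norm{du}_2^2+\int u\ip{b,\xi}&=\tfrac32\norm\xi_2^2+O(E),\label{eq:id1}\\
\norm{\curl\xi}_2^2-2\norm\xi_2^2+\norm{du}_2^2+2\int u\ip{b,\xi}&=O(E).\label{eq:id2}
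\end{align}
\end{lem}
\begin{proof}
By density we may assume $\Phi$ is smooth. Pairing \eqref{eq:lich} with $u\Phi$ gives \eqref{eq:id1}.

Where $\Phi\neq0$, there are unique real numbers $p_j$ and vectors $W_j$ with
$$\nabla_j\Phi=\tfrac12\big(p_j-i\sigma(W_j)\big)\Phi .$$
Let $W$ be the endomorphism $e_j\mapsto W_j$, and let $n=\sum_j(p_je_j+e_j\times W_j)$. The Clifford relation gives
\begin{equation}\label{eq:frame}
\begin{gathered}
D\Phi=\tfrac12\big(\tr W+i\sigma(n)\big)\Phi,\qquad \nabla_j\xi=p_j\xi+W_j\times\xi,\\
\curl\xi=W^{T}\xi+n\times\xi-(\tr W)\xi .
\end{gathered}
\end{equation}
Therefore
$$|\nabla\xi|^2+|W^T\xi|^2=(|p|^2+|W|^2)u^2=4u|\nabla\Phi|^2,$$
and $|\curl\xi-W^T\xi|\leq2|\Phi||D\Phi|$. Since $|D\Phi|\leq\sqrt3|\nabla\Phi|$, it follows that
$$|\nabla\xi|^2+|\curl\xi|^2=4u|\nabla\Phi|^2+O(u|D\Phi||\nabla\Phi|).$$
This also holds, trivially, where $\Phi=0$. Bochner's formula says that
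$$\norm{\nabla\xi}_2^2=\norm{\curl\xi}_2^2+\norm{\dv\xi}_2^2+2\norm\xi_2^2,$$
and $\norm{\dv\xi}_2^2=O(E)$. Hence $2\int u|\nabla\Phi|^2=\norm{\curl\xi}_2^2+\norm\xi_2^2+O(E)$. Substituting this in \eqref{eq:id1} gives \eqref{eq:id2}.
\end{proof}

To get below $2$ we need to know that the extremal case of \eqref{eq:id2} cannot occur, even locally.

\begin{lem}\label{lem:rigid}
On a ball in $\H^3$ with $b=0$, no spinor satisfies $D\Phi=0$, $|\Phi|=1$ and $\curl^2\xi=2\xi$.
\end{lem}
\begin{proof}
For such a spinor $p=0$. By \eqref{eq:frame}, $W$ is symmetric and traceless, and $\nabla_v\xi=Wv\times\xi$. By \eqref{eq:lich},
$$\tfrac32\Phi=\nabla^*\nabla\Phi=\tfrac i2\sigma(\dv W)\Phi+\tfrac14|W|^2\Phi,$$
so $\dv W=0$ and $|W|^2=6$. Consequently
$$\nabla^*\nabla\xi=-\sum_jW_j\times(W_j\times\xi)=(6-W^2)\xi.$$
Since $\curl^2\xi=\nabla^*\nabla\xi-2\xi$, we get $W^2\xi=2\xi$.

So $W$ has an eigenvalue $\mu_1=\pm\sqrt2$. The other two satisfy $\mu_2+\mu_3=-\mu_1$ and $\mu_2\mu_3=-1$. They are constant, distinct, and different from $\pm\sqrt2$. Hence there is a local oriented orthonormal eigenframe $e_1=\xi,e_2,e_3$, with
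$$\nabla_1e_1=0,\qquad\nabla_2e_1=-\mu_2e_3,\qquad\nabla_3e_1=\mu_3e_2 .$$
Put $w_j=\ip{\nabla_je_2,e_3}$. The $e_2$ and $e_3$ components of $\dv W$ are $(\mu_2-\mu_3)w_3$ and $(\mu_2-\mu_3)w_2$, so $w_2=w_3=0$. The sectional curvatures of the planes $e_1\wedge e_2$ and $e_2\wedge e_3$ are then
$$K_{12}=\mu_2\mu_3+w_1(\mu_3-\mu_2),\qquad K_{23}=-\mu_2\mu_3+w_1(\mu_2+\mu_3).$$
From $K_{12}=-1$ we get $w_1=0$, and so $K_{23}=1$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:local}
Let $B'\subset B$ be concentric closed balls of radii $\frac12$ and $1$ in $\H^3$. For every $\eta>0$ there is $C$ with the following property. Let $\Phi$ be a $W^{1,4}$ spinor on $B$, for a connection with $|b|\leq u+1/C$. Suppose that $\curl^2\xi-2\xi=\beta_0+\curl\beta_1$ as distributions. Then
$$\int_{B'}u^2\leq\eta\int_Bu^2+C\int_B\big(|D\Phi|^4+|du|^2+|\beta_0|^2+|\beta_1|^2+u^3\big).$$
\end{lem}
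\begin{proof}
Suppose $(A_n,\Phi_n)$ violates this with $C=n$, and let $t_n^4=\int_Bu_n^2$. Then $\int_Bu_n^3\leq t_n^4/n$, so H\"older's inequality gives $t_n\to0$. Hence $\norm{b_n}_2\to0$. In Coulomb gauge, $A_n$ converges in $W^{1,2}(B)$, and so in $L^4(B)$, to the spin connection $A_0$.

The spinors $\Phi_n/t_n$ have $L^4$ norm one, and $D_{A_n}(\Phi_n/t_n)\to0$ in $L^4$. So $D_{A_0}(\Phi_n/t_n)\to0$ in $L^2$. By elliptic regularity and Rellich's theorem, a subsequence converges in $L^4_{\mathrm{loc}}$ to a harmonic spinor $\Phi$ with $\int_{B'}|\Phi|^4\geq\eta$. Passing to the limit in distributions, $|\Phi|$ is constant and $\curl^2\xi=2\xi$. This contradicts Lemma \ref{lem:rigid}.
\end{proof}

\begin{prop}\label{prop:key}
There are universal constants $\delta\in(0,\frac19)$ and $C$ with the following property. Let $\lambda^*(X)\geq2-\delta$, let $A$ be a spin$^c$ connection over an open set $O\subset X$, and let $\Phi$ be a $W^{1,4}$ spinor with compact support in $O$. Suppose $|b|,|\xi|\leq K$ on $\supp\Phi$. Let $\cB$ be the set of points at distance less than $2$ from $\supp\Phi$ that either lie outside $O$ or have $|b-\xi|>\delta$, and let $\nu$ be the volume of the closed 1-neighborhood of $\cB$. Then
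$$\norm\xi_2^2\leq C\big(\norm{D\Phi}_4^4+\norm{P\xi}_2^2\big)+C_K\nu .$$
\end{prop}
\begin{proof}
Below, $C$ does not depend on $\delta$. Write $I=\int u|\nabla\Phi|^2$ and $G=\norm{D\Phi}_4^4$. The hypotheses give
$$\int u\ip{b,\xi}\geq\int u^3-\delta\norm\xi_2^2-C_K\nu .$$
The inequalities of H\"older and Young give
$$E\leq I^{1/2}\norm\xi_2^{1/2}G^{1/4}\leq\delta(I+\norm\xi_2^2)+C_\delta G.$$
For small $\delta$, \eqref{eq:id1} therefore implies $I\leq C\norm\xi_2^2+C_\delta G+C_K\nu$. Let $Q=\curl^2-2$. Then \eqref{eq:id2} becomes, in the sense of quadratic forms,
\begin{equation}\label{eq:Q}
\ip{Q\xi,\xi}+\norm{du}_2^2+2\int u^3\leq C\delta\norm\xi_2^2+C_\delta G+C_K\nu .
\end{equation}
We have $Q\geq-\delta$ on $\cK$ and $Q=-2$ on $\cE$. Thus
$$\ip{|Q|\xi,\xi}\leq\ip{Q\xi,\xi}+2\delta\norm\xi_2^2+4\norm{P\xi}_2^2.$$
Set $\beta_0=Q(1+\curl^2)^{-1}\xi$ and $\beta_1=\curl\beta_0$. Then $Q\xi=\beta_0+\curl\beta_1$. Since $|t^2-2|\leq2(1+t^2)$, we also have $\norm{\beta_0}_2^2+\norm{\beta_1}_2^2\leq2\ip{|Q|\xi,\xi}$. So the quantity
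$$\mathcal D=G+\norm{du}_2^2+\norm{\beta_0}_2^2+\norm{\beta_1}_2^2+\int u^3$$
satisfies, by \eqref{eq:Q},
\begin{equation}\label{eq:defect}
\mathcal D\leq C\delta\norm\xi_2^2+C_\delta G+C\norm{P\xi}_2^2+C_K\nu .
\end{equation}

Fix $\eta=\vol(B')/(2\vol(B))$ in Lemma \ref{lem:local}, and take $\delta$ smaller than the reciprocal of the resulting constant. For $x\in X$, consider the balls $B'\subset B$ about a lift of $x$ to $\H^3$. If $x$ is farther than $1$ from $\cB$, then either the lemma applies to the lifted data or $u$ vanishes on $B'$. For all other $x$ we use $\int_{B'}u^2\leq CK^2$. Integrating over $x\in X$ gives
$$\norm\xi_2^2\leq\tfrac12\norm\xi_2^2+C\mathcal D+C_K\nu.$$
Combine this with \eqref{eq:defect}, and fix $\delta$ so small that the term $C\delta\norm\xi_2^2$ can be absorbed.
\end{proof}

From now on $\delta$ is this constant, and $\Lambda$ is the width given by Proposition \ref{prop:neck} for $T=4/3$. Note that $2-\delta>T^2$.

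Proposition \ref{prop:key} has a linear form. Suppose $A$ is defined, with $|b|\leq\delta/2$, on the 2-neighborhood of $\supp\Phi$. For a small multiple of $\Phi$ the set $\cB$ is empty, so by homogeneity
\begin{equation}\label{eq:linear}
\norm\Phi_4^4\leq C\big(\norm{D\Phi}_4^4+\norm{P\xi(\Phi)}_2^2\big).
\end{equation}

\subsection{Transmission through a neck}
Inequality \eqref{eq:linear} controls spinors whose current has zero flux through a neck. It says nothing about a wave travelling along the neck, whose current may be nearly exact. We handle such a wave by cancelling its flux against a wave travelling the other way. That one exists is the reciprocity law for two-terminal conductance \cite{Buttiker}. We derive it from the algebra of pairs of projections, as in \cite{ASS}.

\begin{prop}\label{prop:transmit}
Let $\lambda^*(X)\geq2-\delta$, and let $\Omega$ be the domain of a neck of width $\Lambda$ and length $L$. Let $A$ be a spin$^c$ connection on $\Omega$ with $\flux(b)=0$. Let $L/4\leq s<t\leq3L/4$ with $\ell=t-s\geq4\Lambda+12$, and suppose that $|b|\leq\delta/2$ on $X[s-\Lambda-2,t+\Lambda+2]$. Then every solution of $D\Psi=0$ on $\Omega$ satisfies
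$$|\flux\xi(\Psi)|\leq C\ell^{-1/6}\int_{B_s\cup B_t}|\Psi|^2,$$
where $C$ is universal.
\end{prop}
\begin{proof}
Cap off each of $\partial_1\Omega$ and $\partial_2\Omega$ by a connected oriented 3-manifold, obtaining a closed manifold $Y$. Since $\flux(b)=0$, the first Chern class has total degree zero on the boundary of each cap, so the spin$^c$ structure extends to $Y$. Extend the metric and the connection arbitrarily. No constant below depends on these extensions.

Let $\chi=\chi_{s,t}$ and $h=h_{s+\Lambda+2,\,t-\Lambda-2}$, extended to $Y$ by constants on the caps. Then $h=0$ on $B_s$, $h=1$ on $B_t$, and $\chi=1$ on $\supp dh$. Choose a smooth $\kappa:Y\to[0,1]$ supported in $B_s\cup B_t$, with $|d\kappa|\leq C$ and $\kappa=1$ on $\supp d\chi$.

\emph{The scattering operator.} An element $\phi$ of the kernel of $D\mp i\kappa^2$ satisfies $\kappa\phi=0$ and $D\phi=0$, so it vanishes by unique continuation. Thus $D-i\kappa^2$ is invertible. For $f\in L^2(B_s\cup B_t;S)$ set
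$$\phi_f=(D-i\kappa^2)^{-1}\kappa f,\qquad\cT f=2i\kappa\phi_f,\qquad\cS=1+\cT .$$
Then $D\phi_f=\frac12\kappa(f+\cS f)$, and \eqref{eq:div} gives the pointwise identity
\begin{equation}\label{eq:unitary}
|\cS f|^2-|f|^2=2\dv\xi(\phi_f).
\end{equation}
Integrating over $Y$ shows that $\cS$ is an isometry. As $\cT$ is compact, $\cS$ is unitary.

In particular $\norm{\kappa\phi_f}_2$ and $\norm{D\phi_f}_2$ are at most $\norm f_2$, and so $\norm{D(\kappa^2\phi_f)}_2\leq C\norm f_2$. By \eqref{eq:lich} and the inequalities of Kato and Sobolev on $B_s\cup B_t$,
\begin{equation}\label{eq:L4}
\norm{\kappa\cT f}_4=2\norm{\kappa^2\phi_f}_4\leq C\norm f_2 .
\end{equation}
The same bound holds for $\kappa\cT^*$, because $\cT^*=-\cT\cS^*$.

\emph{The flux operator.} Let $\Pi$ be multiplication by the indicator function of $B_s$. Let $\Pi'=\cS^*\Pi\cS$ and
$$\cJ=\Pi'-\Pi=\Pi\cT+\cT^*\Pi\cS .$$
This operator is compact and self-adjoint, and its norm $q$ is at most $1$. By \eqref{eq:unitary} and \eqref{eq:L4},
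\begin{equation}\label{eq:J}
\ip{\cJ f,f}=2\ip{\xi(\phi_f),dh},\qquad\norm{\kappa\cJ f}_4\leq C\norm f_2 .
\end{equation}
We will show that $q\leq C\ell^{-1/6}$, and may assume $q>0$.

At least one of $q$ and $-q$ is an eigenvalue of $\cJ$. We claim that both are. The operator $\mathcal R=1-\Pi-\Pi'$ anticommutes with $\cJ$ and satisfies $\mathcal R^2=1-\cJ^2$. This proves the claim if $q<1$. The eigenspace of $\cJ$ for $-1$ is the kernel of $\Pi\cS\Pi$ on the range of $\Pi$. The eigenspace for $+1$ is carried by $\cS$ onto the kernel of the adjoint $\Pi\cS^*\Pi$. These kernels have the same dimension, because $\Pi\cS\Pi$ is a compact perturbation of the identity on the range of $\Pi$. This proves the claim if $q=1$.

Let $f_\pm$ be unit eigenvectors for $\pm q$. Let $f=f_+\pm f_-$, with either sign, and let $\Phi=\chi\phi_f$. By \eqref{eq:J}, $\norm{\kappa f}_4\leq C/q$. The spinor
$$D\Phi=\chi(\kappa f+i\kappa^2\phi_f)+i\sigma(d\chi)\kappa^2\phi_f$$
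is supported in $B_s\cup B_t$ and has $L^4$ norm at most $C/q$. In particular $\Phi\in W^{1,4}$.

Now regard $\Phi$ as a spinor on $\Omega\subset X$. Since $\ip{\cJ f,f}=0$, we have $\ip{\xi(\Phi),dh}=0$. So $\dv\xi(\Phi)$ has integral zero on each of $B_s$ and $B_t$. By Lemma \ref{lem:div} and \eqref{eq:div},
$$\norm{P\xi(\Phi)}_2\leq C\norm{D\Phi}_4\norm\Phi_4 .$$
Then \eqref{eq:linear} gives $\norm\Phi_4\leq C\norm{D\Phi}_4\leq C/q$.

This holds for both signs, so $\norm{\chi\phi_{f_+}}_4\leq C/q$. By \eqref{eq:J} and \eqref{eq:capacity},
$$q=2\ip{\xi(\chi\phi_{f_+}),dh}\leq Cq^{-2}\ell^{-1/2}.$$
Hence $q\leq C\ell^{-1/6}$.

Finally, let $D\Psi=0$ on $\Omega$. Then $\chi\Psi=\phi_f$ for $f=i\sigma(d\chi)\Psi-i\kappa\chi\Psi$. Therefore
$$2|\flux\xi(\Psi)|=|\ip{\cJ f,f}|\leq Cq\int_{B_s\cup B_t}|\Psi|^2.\qedhere$$
\end{proof}

\section{Monopoles with prescribed flux}\label{sec:monopoles}

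We use the following published results.
\begin{enumerate}[label=(\arabic*)]
\item\label{it:gabai} A closed oriented irreducible 3-manifold that contains a connected, homologically nontrivial, Thurston norm minimizing surface of genus at least two has a smooth cooriented taut foliation \cite[Theorem 5.5]{Gabai}.
\item\label{it:myers} Every link in a closed connected oriented 3-manifold is homotopic to a link whose exterior is irreducible, has incompressible boundary, and contains no essential torus or annulus \cite{Myers}.
\item\label{it:km} A closed oriented 3-manifold $Z\neq S^1\times S^2$ with a smooth cooriented taut foliation embeds as a separating hypersurface in a closed symplectic 4-manifold $\widehat Z$ such that $b^+(\widehat Z)>1$ and $H^2(\widehat Z;\Z)\to H^2(Z;\Z)$ is onto. This is \cite[Proposition 15]{KM04}, which builds on \cite{ET,Eliashberg}.
\item\label{it:taubes} The canonical spin$^c$ structure of such a $\widehat Z$ has nonzero Seiberg--Witten invariant \cite{Taubes}. By the adjunction inequality \cite{KM94,MST}, its first Chern class vanishes on every embedded torus of self-intersection zero.
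\end{enumerate}

\begin{lem}\label{lem:embed}
Let $\Omega$ be a compact connected oriented irreducible 3-manifold with at least two boundary components, none of them a sphere. Then $\Omega$ embeds in a closed oriented irreducible 3-manifold $Z$ with a smooth cooriented taut foliation, in such a way that $Z\setminus\Omega$ is connected and each component of $\partial\Omega$ is homologous in $Z$ to a sum of embedded tori.
\end{lem}
\begin{proof}
Attach a handlebody to each boundary component $\Sigma$ of genus $g\geq2$. The kernels of the maps from $H_1(\Sigma;\Q)$ to the homology of $\Omega$ and to that of the handlebody are isotropic, so they are proper subspaces.

Choose a pants decomposition of $\Sigma$ by nonseparating curves. The mapping class group acts on homology through $\mathrm{Sp}(2g,\Z)$. This is Zariski dense in the connected group $\mathrm{Sp}(2g,\R)$, which is transitive on nonzero vectors. So after applying a mapping class, no pants curve lies in either kernel. Each pair of pants is then incompressible on both sides.

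Drill out all the pants curves, and call the result $Y_0$. It is obtained by gluing irreducible manifolds along incompressible surfaces, so it is irreducible. Its boundary consists of $k\geq2$ tori, which are therefore incompressible. It contains a copy of $\Omega$, shrunk away from $\partial\Omega$, each of whose boundary components is homologous to a sum of these tori.

By \ref{it:myers}, there is a link in $S^1\times S^2$ with $k$ nullhomotopic components whose exterior $Y_1$ has the properties listed there. Glue $Y_0$ to $Y_1$ along their boundaries to obtain $Z$. Then $Z$ is irreducible and $Z\setminus\Omega$ is connected.

The generator of $H^1(S^1\times S^2)$ vanishes on $\partial Y_1$, so it gives a class in $H^1(Z)$ that is nonzero on $Y_1$. Every incompressible torus in $Z$ can be isotoped off $Y_1$. Hence a norm minimizing surface dual to this class has a homologically nontrivial component of genus at least two. Now apply \ref{it:gabai}.
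\end{proof}

The next proposition is the neck stretching argument of \cite{KM94,KM97}. We give the proof because we need a perturbation in an arbitrary cohomology class.

\begin{prop}\label{prop:exist}
Let $Z$ be as in \ref{it:km}. There is a spin$^c$ structure on $Z$, whose first Chern class vanishes on all embedded tori, such that for every Riemannian metric and every smooth coclosed 1-form $\theta$ the equations
\begin{equation}\label{eq:SW}
D_A\Psi=0,\qquad b_A+\theta=\xi(\Psi)
\end{equation}
have a smooth solution.
\end{prop}
\begin{proof}
Take the restriction of the canonical spin$^c$ structure of $\widehat Z$. The statement about tori follows from \ref{it:taubes}. By \ref{it:km}, $\star\theta$ extends to a closed 2-form $\Theta$ on $\widehat Z$ that is pulled back from $Z$ on a collar. Choose a metric on $\widehat Z$ that is a product on this collar, and insert a cylinder $[0,n]\times Z$. In this proof $C$ is independent of $n$.

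Write the curvature of the determinant connection as $2iF$, and put $G=F+\Theta$. Consider the Seiberg--Witten equations with $F^+$ replaced by $G^+$. They have a solution: otherwise, by compactness, the moduli space would be empty for all nearby perturbations, contrary to \ref{it:taubes}. On the cylinder, in temporal gauge $A=A_0+ia(t)$ and after a constant rescaling of the spinor, the equations read \cite[Section 4]{KM07}
$$\dot\Psi=-D_A\Psi,\qquad\dot a=\xi(\Psi)-b_A-\theta .$$

The Weitzenb\"ock formula and the maximum principle bound the spinor, and hence $G^+$, pointwise by $C$. Integrating the same formula against a cutoff bounds the $L^2$ norm of the covariant derivative of the spinor on each unit segment of the cylinder. So there are $t_1\in[0,1]$ and $t_2\in[n-1,n]$ at which $|\ip{D_A\Psi,\Psi}_{L^2(Z)}|\leq C$.

The integral of $G\wedge G$ over the whole 4-manifold is a cohomological constant. Its integral over the complement of $[t_1,t_2]\times Z$ is at most the integral of $|G^+|^2$ there, which is at most $C$. Hence
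$$\int_{[t_1,t_2]\times Z}G\wedge G\geq-C .$$
On the cylinder $G=dt\wedge\dot a+\star(b_A+\theta)$, so $G\wedge G=2\ip{\dot a,b_A+\theta}\,dt\wedge d\!\vol$. The equations give
$$\frac d{dt}\ip{D_A\Psi,\Psi}=-2\|\dot\Psi\|_2^2-\ip{\dot a,\xi}=-2\|\dot\Psi\|_2^2-\norm{\dot a}_2^2-\ip{\dot a,b_A+\theta}.$$
Therefore $\int_{t_1}^{t_2}(2\|\dot\Psi\|_2^2+\norm{\dot a}_2^2)\,dt\leq C$.

As $n\to\infty$, we obtain slices $(A_n,\Psi_n)$ with $|\Psi_n|\leq C$ that solve \eqref{eq:SW} up to errors tending to zero in $L^2$. Their curvatures are bounded in $L^2$. After gauge transformations they are in Coulomb gauge and bounded in $W^{1,2}$. A weak limit solves \eqref{eq:SW}, and it is smooth by elliptic regularity.
\end{proof}

We can now prove the bound for open manifolds.

\begin{thm}[cf. Theorem \ref{intro:open}]\label{thm:open}
Every noncompact hyperbolic 3-manifold $X$ satisfies $\lambda^*(X)<2-\delta$.
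\end{thm}
\begin{proof}
Suppose $\lambda^*(X)\geq2-\delta$. Then $\inj(X)\geq r_0$, and by Proposition \ref{prop:neck} there is a neck $(\g,\tau)$ of width $\Lambda$ and arbitrarily large length $L$. Let $\Omega$ be its domain. All constants $C$ below are universal.

Put $\theta=L^{-1/2}\theta_\g$. This form is coclosed near $\Omega$, and for large $L$ it satisfies
$$\flux(\theta)=L^{-1/2},\qquad\norm\theta_2\leq C,\qquad\norm\theta_\infty\leq\delta/4 .$$
Embed $\Omega$ in $Z$ using Lemma \ref{lem:embed}, and extend the hyperbolic metric of $\Omega$ arbitrarily. The closed form $\star\theta$ has total integral zero on $\partial\Omega$, and $Z\setminus\Omega$ is connected. So $\star\theta$ extends from $\Omega$ to a closed form on $Z$.

Let $(A,\Psi)$ be the restriction to $\Omega$ of the solution given by Proposition \ref{prop:exist}, and write $\xi=\xi(\Psi)$ and $u=|\Psi|^2$. The first Chern class vanishes on every component of $\partial\Omega$. Hence
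\begin{equation}\label{eq:flux}
\flux(b)=0,\qquad\flux(\xi)=L^{-1/2}.
\end{equation}

\emph{A pointwise bound.} With $\Delta=d^*d$, equations \eqref{eq:lich} and \eqref{eq:SW} give
\begin{equation}\label{eq:sub}
\tfrac12\Delta u\leq2u-u^2\qquad\text{on }\Omega.
\end{equation}
Let $\zeta$ be a standard cutoff supported in a ball of radius $r_0/2$ contained in $\Omega$. At a positive maximum of $\zeta^2u$ we have $\zeta\,du=-2u\,d\zeta$, and so
$$0\leq\Delta(\zeta^2u)\leq Cu-2\zeta^2u^2.$$
It follows that $u\leq C$ and $|b|\leq C$ on $X[2\Lambda+6,L-2\Lambda-6]$, whatever the geometry of $Z\setminus\Omega$.

\emph{An integral bound.} Let $s_0=2\Lambda+8$, $\chi=\chi_{s_0,L-s_0}$ and $\Phi=\chi\Psi$. Then $\norm{D\Phi}_4\leq C$. Where $\chi=1$ we have $|b-\xi(\Phi)|=|\theta|\leq\delta$. So the set $\cB$ of Proposition \ref{prop:key} lies in $B_{s_0}\cup B_{L-s_0}$, and $\nu\leq C$.

We have $\xi(\Phi)=\chi^2b+\chi^2\theta$. The divergence of $\chi^2b$ is bounded and supported in the same two balls, and by \eqref{eq:flux} it has integral zero on each. Lemma \ref{lem:div} gives $\norm{P\xi(\Phi)}_2\leq C+\norm\theta_2\leq C$. By Proposition \ref{prop:key},
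\begin{equation}\label{eq:energy}
\int_{X[s_0+1,\,L-s_0-1]}u^2\leq C .
\end{equation}

\emph{The contradiction.} Fix $\ell\geq4\Lambda+12$, and let $L$ be much larger than $\ell$. Averaging \eqref{eq:energy} over $s\in[L/4,L/2]$, we find an $s$ such that, with $t=s+\ell$,
$$\int_{B_s\cup B_t}u^2\leq\frac CL,\qquad\int_{X[s-\Lambda-3,\,t+\Lambda+3]}u^2\leq\frac{C\ell}L .$$
By \eqref{eq:sub} and the mean value inequality, the second bound gives $u\leq C(\ell/L)^{1/2}$ on $X[s-\Lambda-2,t+\Lambda+2]$. So for large $L$ we have $|b|\leq u+|\theta|\leq\delta/2$ there. Proposition \ref{prop:transmit} and the first bound now give
$$L^{-1/2}=\flux(\xi)\leq C\ell^{-1/6}\int_{B_s\cup B_t}u\leq C\ell^{-1/6}L^{-1/2}.$$
This is false when $\ell$ is large.
\end{proof}

\section{Counting eigenvalues}\label{sec:count}

To pass from open manifolds to closed ones, we take a geometric limit at a typical base point, in the spirit of \cite{BS}. Exact forms with very small eigenvalue can become coclosed in such a limit, so we first check that there are few of them.

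Fix $\e_0>0$ so small that the set $\{\inj<2\e_0\}$ in any closed hyperbolic 3-manifold $M$ is a disjoint union of tubes. The thick part $M_{\mathrm{th}}=\{\inj\geq\e_0\}$ is then connected.

\begin{lem}\label{lem:scalar}
We have $\vol(M)\leq C\vol(M_{\mathrm{th}})$. For every $j$ there is $a_j>0$, independent of $M$, such that the Laplacian on functions has at most $4^{-j}\vol(M)$ eigenvalues in $(0,a_j]$.
\end{lem}
\begin{proof}
In a tube, the gradient of the distance to the core has divergence at least $2$. So functions supported in tubes satisfy $\norm f_2\leq\norm{df}_2$. Multiplying an arbitrary $f$ by a Lipschitz cutoff of the injectivity radius, we get
\begin{equation}\label{eq:thick}
\norm f_2^2\leq C\big(\norm f_{L^2(M_{\mathrm{th}})}^2+\norm{df}_2^2\big).
\end{equation}
Taking $f=1$ gives the first claim.

Take a maximal $\e_0/2$-separated subset of $M_{\mathrm{th}}$, and join points at distance at most $\e_0$. This graph is connected, has bounded degree, and has at most $C\vol(M)$ vertices. A maximal set of vertices at pairwise graph distance more than $2k$ has at most $1+C\vol(M)/k$ elements.

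Suppose $f$ has mean zero on the $\e_0$-ball about each of these vertices. Applying the Poincar\'e inequality along chains of at most $2k$ edges gives $\norm f_{L^2(M_{\mathrm{th}})}\leq C_k\norm{df}_2$. By \eqref{eq:thick} and the minimax principle, there is a positive constant depending only on $k$ below which there are at most $C\vol(M)/k$ positive eigenvalues. Now take $k$ large.
\end{proof}

\begin{prop}\label{prop:limit}
Let $\lambda>0$, and let $M_n$ be closed hyperbolic 3-manifolds with $V_n=\vol(M_n)\to\infty$ and $N(M_n,\lambda)/V_n\to0$. Then a subsequence, with suitable base points, converges smoothly to a noncompact hyperbolic 3-manifold $X$ with $\lambda^*(X)\geq\lambda$.
\end{prop}
\begin{proof}
Let $E_{n,j}$ be the span of the coclosed eigenforms on $M_n$ with eigenvalue less than $\lambda$ and the exact eigenforms with eigenvalue at most $a_j$. Let $\Pi_{n,j}$ be the orthogonal projection onto $E_{n,j}$. Every $W^{1,2}$ form $\alpha$ on $M_n$ satisfies
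\begin{equation}\label{eq:split}
\norm\alpha_2^2\leq\lambda^{-1}\norm{d\alpha}_2^2+a_j^{-1}\norm{d^*\alpha}_2^2+\norm{\Pi_{n,j}\alpha}_2^2 .
\end{equation}

Let $e_{n,j}=\sum_i|\omega_i|^2$, for an orthonormal basis $\omega_i$ of $E_{n,j}$. Choose $j_n\to\infty$ with $N(M_n,\lambda)\leq4^{-j_n}V_n$, and put $f_n=\sum_{1\le j\leq j_n}2^je_{n,j}$. By Lemma \ref{lem:scalar}, $\int f_n\leq2V_n$. So the function
$$x\longmapsto\int_{M_n}e^{-3d(x,y)}f_n(y)\,dy$$
has integral at most $CV_n$, and it is at most $C$ at some point $x_n$ of the thick part. Thus $\int_{B(x_n,R)}e_{n,j}\leq Ce^{3R}2^{-j}$ for all $R$ and all $j\leq j_n$. Splitting $\alpha$ into its parts inside and outside $B(x_n,R)$, we obtain
\begin{equation}\label{eq:ghost}
\norm{\Pi_{n,j}\alpha}_2\leq C_R2^{-j/2}\norm\alpha_2+\norm\alpha_{L^2(M_n\setminus B(x_n,R))}.
\end{equation}

Since the $x_n$ lie in the thick parts, a subsequence of $(M_n,x_n)$ converges to a pointed hyperbolic manifold $(X,x)$. It is noncompact because $V_n\to\infty$.

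Let $\omega\in\cK$ on $X$, with $\norm\omega_2=1$ and $d\omega\in L^2$. Let $\zeta_k$ be compactly supported cutoffs increasing to $1$, with $\norm{d\zeta_k}_\infty\to0$. Transplant $\zeta_k\omega$ to $M_n$, and apply \eqref{eq:split} and \eqref{eq:ghost}. Let $n\to\infty$ and then $k\to\infty$. The term involving $d^*$ disappears, and we are left with
$$1\leq\lambda^{-1}\norm{d\omega}_2^2+\big(C_R2^{-j/2}+\norm\omega_{L^2(X\setminus B(x,R))}\big)^2 .$$
Letting $j\to\infty$ and then $R\to\infty$ gives $\norm{d\omega}_2^2\geq\lambda$.
\end{proof}

\begin{thm}[cf. Theorems \ref{intro:count} and \ref{intro:expander}]\label{thm:count}
Let $M_n$ be closed hyperbolic 3-manifolds with $\vol(M_n)\to\infty$. Then
$$\liminf_{n\to\infty}\frac{N(M_n,2-\delta)}{\vol(M_n)}>0 .$$
If the first positive eigenvalues of the $M_n$ on functions are bounded away from zero, the same holds with any $\lambda>1$ in place of $2-\delta$.
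\end{thm}
\begin{proof}
If the first statement failed, Proposition \ref{prop:limit} would give a noncompact $X$ with $\lambda^*(X)\geq2-\delta$. This contradicts Theorem \ref{thm:open}.

If the second failed, we would get a noncompact limit $X$ with $\lambda^*(X)>1$. By Proposition \ref{prop:neck}, $X$ has necks of a fixed width and arbitrarily large length $L$. The compactly supported function $\chi=\chi_{1,L-1}$ satisfies $\norm{d\chi}_2^2\leq C$ and $\norm\chi_2^2\geq L/C$, with $C$ independent of $L$. Transplant it to $M_n$ and subtract its mean. As $\vol(M_n)\to\infty$, this shows that the first positive eigenvalue is eventually at most $2C^2/L$ along the subsequence. For large $L$ this is a contradiction.
\end{proof}

Theorems \ref{intro:count} and \ref{intro:expander} follow, since counterexamples with $c=1/n$ and $V_0=n$ would form a sequence violating Theorem \ref{thm:count}.

\begin{cor}\label{cor:finite}
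For every $k$, only finitely many closed hyperbolic 3-manifolds satisfy $N(M,2-\delta)\leq k$.
\end{cor}
\begin{proof}
Their volumes are bounded by Theorem \ref{intro:count}. Their injectivity radii are bounded below by Lemma \ref{lem:thin}, applied with $k+1$, and the minimax principle. Only finitely many closed hyperbolic 3-manifolds satisfy both bounds, by Cheeger's finiteness theorem and Mostow rigidity.
\end{proof}

\end{document}
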